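\documentclass[journal]{IEEEtran}
\usepackage{cite,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Asymptotically Good Wozencraft Codes via the Dilution of Burst Erasures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Wozencraft ensemble consists of the rate-$1/2$ binary codes $x\mapsto(x,\alpha x)$, where the product is taken in a field $\F_2[X]/(f)$ of degree $k$. Almost all of these codes have minimum distance linear in $k$, but the best distance proven for an efficiently constructed member has been of order $\sqrt{k}$. In this work, we construct members with linear distance. We first show that, for suitable moduli, reduction modulo $f$ acts on a codeword like a single burst of erasures. Following the burst analysis of spatially-coupled codes, we dilute this burst over many short component codes. This gives an explicit residue class of moduli, each with an explicit multiplier of linear distance and a polynomial-time decoder. An irreducible modulus in the class is found with zero error in expected polynomial time. We then turn to deterministic constructions for the fixed modulus $X^k+X^{k/2}+1$ with $k=2\cdot3^j$. Here we obtain distance $\Omega(k/\log k)$ at rate $1/2$, and linear distance at rate $1/3$ or, after puncturing, at rates arbitrarily close to $1/2$. Finally, we construct deterministically good systematic quasi-cyclic codes of index three, and time-invariant binary convolutional codes whose free distance is linear in the constraint length.
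\end{abstract}

\section{Introduction and Motivation}
\label{sec:intro}

The Wozencraft ensemble, described by Massey in 1963~\cite{Massey}, is one of the smallest ensembles that attain the Gilbert--Varshamov bound. A member is specified by one element $\alpha$ of the field with $2^k$ elements, and it encodes $x$ as $(x,\alpha x)$. Justesen obtained the first explicit asymptotically good binary codes by using \emph{all} members as inner codes~\cite{Justesen72}, which avoids having to identify a good one. Identifying one has remained an open problem. A random $\alpha$ is good with high probability, but no efficient test is known that confirms this for the sampled value. The situation is similar for two related ensembles that encode by polynomial multiplication, namely systematic quasi-cyclic codes~\cite{CPW,Kasami} and time-invariant convolutional codes~\cite{Costello}.

To our knowledge, the best result for the Wozencraft ensemble is that of Guruswami and Li~\cite{GL}. They use Sidon sets to reach distance $\Omega(\sqrt{k})$ when $k+1$ is a prime for which $2$ is a primitive root, and they leave linear distance open. Square-root bounds for algebraic families of double circulant codes were given earlier in~\cite{Calderbank,RL}. In~\cite{MCJ,Justesen73}, the free distance of certain time-invariant convolutional codes is bounded by the distance of cyclic codes. Linear growth with the constraint length is obtained in~\cite{Justesen73}, but for time-varying codes. Very recently, explicit asymptotically good tree codes have been constructed~\cite{DO,Wang}. A tree code is required to be causal, but it need not be time-invariant.

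A natural approach to these problems is concatenation~\cite{Forney66}, which is known to be compatible with cyclic symmetry~\cite{BJ,Jensen}. However, a rate-$1/2$ Wozencraft code is defined by a \emph{single} linear equation over a field. There is no second equation in which to place an outer code, and the modulus has no factors that could be shared between an inner and an outer code.

We get around this obstacle with an idea from the study of burst-erasure channels. In~\cite{ARS}, Aref, Rengaswamy and Schmalen consider spatially-coupled LDPC codes of coupling width $w$ in which a whole spatial position is erased. They show that the burst is diluted: the decoder behaves like that of the uncoupled ensemble at erasure probability $1/w$. The remaining failures, also when scattered erasures are added, are governed by small configurations, which they count and which can be expurgated. We use a worst-case form of this analysis, with classical depth-$w$ interleaving in the role of coupling. In our setting the burst does not come from a channel. It is an unknown polynomial created by the reduction modulo $f$, and it accompanies the scattered ones of a low-weight codeword.

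Our main result is a construction of rate-$1/2$ Wozencraft codes with linear distance, for every large $k$. Randomness is used only to find an irreducible polynomial in an explicit residue class, and the output is always correct. We then give deterministic constructions for a standard trinomial modulus. They use elliptic curves as a substitute for missing roots of unity, an idea that we take from Couveignes and Lercier~\cite{CL}. We do not obtain a \emph{deterministic} construction with linear distance at rate exactly $1/2$, and our constants are far below the Gilbert--Varshamov bound.

Section~\ref{sec:prelims} fixes the notation and provides two basic lemmas. Section~\ref{sec:half} contains the rate-$1/2$ construction and its decoder. Section~\ref{sec:general} treats the fixed modulus, quasi-cyclic codes and convolutional codes. Section~\ref{sec:conclusions} summarizes the results and the remaining questions.

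\section{Preliminaries \& Motivation}
\label{sec:prelims}

\subsection{Notation}

We identify a binary polynomial with its sequence of coefficients, and $\wt(z)$ is the number of nonzero coefficients of $z$. Logarithms are to base $2$, and $h_2$ is the binary entropy function. For $\theta\le1/2$, at most $2^{nh_2(\theta)}$ words of length $n$ have weight at most $\theta n$. We use $\deg 0=-\infty$.

\subsection{The Wozencraft Ensemble}

For $f\in\F_2[X]$ of degree $k$ and $\alpha\in\F_2[X]$, let $\W(f,\alpha)$ be the set of pairs $(x,y)$ with
\[
\deg x<k,\qquad \deg y<k,\qquad y\equiv\alpha x \pmod f .
\]
This is a binary linear code of length $2k$ and dimension $k$. It is a \emph{Wozencraft code} if $f$ is irreducible. As in~\cite{GL}, weights are always measured in the polynomial basis $1,X,\ldots,X^{k-1}$.

\subsection{Columns and Bursts}

Fix a positive integer $w$ and put $Y=X^w$. Every $z\in\F_2[X]$ has a unique expansion
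\[
z(X)=\sum_{r=0}^{w-1}X^r z_r(Y).
\]
We call $z_r\in\F_2[Y]$ the $r$th \emph{column} of $z$. It collects the positions congruent to $r$ modulo $w$, so that $\wt(z)=\sum_r\wt(z_r)$.

\begin{lemma}[Dilution]\label{lem:dilution}
\begin{itemize}
\item[(i)] An interval of at most $\ell w$ positions meets every column in at most $\ell$ consecutive positions. If $\deg z<\ell w$, then $\deg z_r<\ell$ for all $r$.
\item[(ii)] For $G\in\F_2[Y]$, the columns of $G(X^w)z$ are $Gz_r$. In particular, $G(X^w)$ divides $z$ if and only if $G$ divides every $z_r$.
\end{itemize}
\end{lemma}
\begin{proof}
Any $\ell w$ consecutive integers contain exactly $\ell$ members of each residue class modulo $w$, which gives (i). Part (ii) follows from the uniqueness of the expansion.
\end{proof}

We also need polynomials whose multiples occupy many columns. They come from the usual correspondence between binary polynomial codes and constacyclic Reed--Solomon outer codes~\cite{BJ,Jensen}. For $t\ge3$, let
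\begin{equation}\label{eq:we}
w=2^t-1,\qquad e=3t .
\end{equation}
Let $\beta$ be a primitive element of $\F_{2^e}$, let $\zeta\in\F_{2^e}$ have order $w$, and put $\xi=\beta^w$. The order of $\xi$ is $2^{2t}+2^t+1>2^{e/2}$. Hence $\xi$ lies in no proper subfield, and its minimal polynomial $p$ over $\F_2$ has degree $e$. For an interval $J\subseteq\{0,\ldots,w-1\}$, let $R_J\in\F_2[X]$ be the product of the minimal polynomials of the elements $\beta\zeta^j$, $j\in J$. All of these objects can be computed in time $2^{O(t)}$.

\begin{lemma}\label{lem:outer}
Let $J$ be an interval with $d$ elements.
\begin{itemize}
\item[(i)] We have $\deg R_J=de$. The polynomial $R_J$ is coprime to $R_{J'}$ if $J\cap J'=\emptyset$, and to $G(X^w)$ for every irreducible $G\neq p$.
\item[(ii)] If $z$ is divisible by $R_J$ but not by $p(X^w)$, then $z$ has more than $d$ nonzero columns. This applies to every nonzero multiple of $R_J$ of degree less than $ew$.
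\item[(iii)] A multiple of $R_J$ of degree less than $ew$ can be recovered in time $2^{O(t)}$ after at most $d/2$ of its columns have been changed.
\end{itemize}
\end{lemma}
\begin{proof}
Since $(\beta\zeta^j)^w=\xi$, each $\beta\zeta^j$ has degree $e$ over $\F_2$. If $(\beta\zeta^j)^{2^i}=\beta\zeta^{j'}$, then $\xi^{2^i}=\xi$, so $e$ divides $i$ and $j=j'$. The minimal polynomials are therefore distinct. Moreover, $G(X^w)$ takes the value $G(\xi)\ne0$ at $\beta\zeta^j$. This proves (i).

If $R_J$ divides $z$, then
\[
0=z(\beta\zeta^j)=\sum_{r=0}^{w-1}\beta^r z_r(\xi)\,\zeta^{jr},\qquad j\in J .
\]
Thus $(\beta^rz_r(\xi))_r$ belongs to a Reed--Solomon code of length $w$ whose nonzero words have weight at least $d+1$. By Lemma~\ref{lem:dilution}(ii), this vector is zero only if $p(X^w)$ divides $z$. This proves (ii). For (iii), decode the Reed--Solomon code~\cite{vanLint}, and note that $z_r(\xi)$ determines $z_r$ when $\deg z_r<e$.
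\end{proof}

\subsection{Motivation}

Suppose that a word is divisible both by $G(X^w)$ and by $R_J$. The first condition can force every nonzero column to be heavy, and the second forces many columns to be nonzero. A Wozencraft codeword satisfies no such divisibility conditions. We will see that it can nevertheless satisfy them \emph{up to an unknown burst}. By Lemma~\ref{lem:dilution}, every column receives the same share of this burst. It is then enough that each column has more parity checks than unknown burst symbols.

\section{Distance Analysis at Rate $1/2$}
\label{sec:half}

\subsection{The Reduction Modulo $f$ as a Burst}

\begin{lemma}\label{lem:burst}
Let $f=a\alpha+b$, where $\deg a=s<k$, $\deg\alpha=k-s$ and $\deg b\le s$. For every $(x,y)\in\W(f,\alpha)$ there are polynomials $u$ and $v$ with $\deg u<s$ and $\deg v<k-s$ such that
\begin{equation}\label{eq:uv}
x=u+va,\qquad y=\alpha u+vb .
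\end{equation}
\end{lemma}
\begin{proof}
Write $y=\alpha x+vf$. As $\deg(y+\alpha x)<2k-s$ and $\deg f=k$, we have $\deg v<k-s$. Put $u=x+va$. Then
\[
\alpha u=\alpha x+v(f+b)=y+vb .
\]
The right-hand side has degree less than $k$, so $\deg u<s$.
\end{proof}

We know nothing about the $s$ coefficients of $u$, and we treat them as a burst of erasures. However, \eqref{eq:uv} gives \emph{two} congruences that involve the same burst:
\[
x\equiv u \pmod a,\qquad y\equiv\alpha u \pmod b .
\]
Together they provide up to $2s$ parity checks against $s$ erasures.

\subsection{Expurgation of the Column Code}

We next choose the checks seen by one column. To do so, we count the configurations that consist of a diluted burst and a few scattered ones.

\begin{lemma}\label{lem:inner}
Let $n$ be large enough and $m=2\lfloor n/20\rfloor$. In time $2^{O(n)}$, one can find distinct irreducible $G_1,G_2\in\F_2[Y]$ of degree $m$ and a nonzero $\lambda\in\F_2[Y]$ of degree less than $m$ with the following property. Every nonzero triple $(x,y,u)$ that satisfies
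\begin{equation}\label{eq:inner}
\begin{gathered}
\deg x<n,\qquad \deg y<n,\qquad \deg u<3m/2,\\
x\equiv u \pmod{G_1},\qquad y\equiv\lambda u \pmod{G_2}
\end{gathered}
\end{equation}
has $\wt(x)+\wt(y)>n/1024$.
\end{lemma}
\begin{proof}
For large $n$ we have $n/11\le m\le n/10$. The number $I$ of irreducible polynomials of degree $m$ satisfies $2^m/(2m)\le I\le 2^m$. Choose $G_1$ and $G_2$ uniformly among them, and choose $\lambda$ uniformly among all polynomials of degree less than $m$, all independently. Put $\pi=12/I\le24m2^{-m}$.

A nonzero polynomial of degree less than $n$ has at most $11$ irreducible factors of degree $m$. Hence the first congruence holds with probability at most $\pi$ if $x\ne u$. For the same reason, the second one holds with probability at most $\pi$ if $u=0$ and $y\neq0$. If $u\ne0$, then either $G_2$ divides $u$ or $\lambda u$ is uniform modulo $G_2$. In that case the second congruence holds with probability at most $11/I+2^{-m}\le\pi$. The two congruences are independent events.

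Since $h_2(1/1024)<1/88$, at most $2^{2n/88}\le2^{m/4}$ pairs $(x,y)$ have weight at most $n/1024$. Fix such a pair. A nonzero triple with $u\in\{0,x\}$ satisfies \eqref{eq:inner} with probability at most $\pi$. Each of the other triples, of which there are at most $2^{3m/2}$, does so with probability at most $\pi^2$. Including the events $G_1=G_2$ and $\lambda=0$, the choice fails with probability at most
\[
2^{m/4}\left(2\pi+2^{3m/2}\pi^2\right)+\frac{2}{I}=O\!\left(m^22^{-m/4}\right).
\]
This is less than one for large $n$. There are $2^{O(n)}$ choices and $2^{O(n)}$ triples, so exhaustive search finds a valid choice.
\end{proof}

\subsection{The Construction}

Given a large $k$, let $t$ be the largest integer with $t(2^t-1)\le k$, and define $w$ and $e$ by~\eqref{eq:we}. Put
\[
n=\lceil k/w\rceil,\qquad m=2\lfloor n/20\rfloor,\qquad d=\lfloor mw/(2e)\rfloor .
\]
From $tw\le k<(t+1)(2w+1)$ we get $t\le n\le 3t=e$. In particular, $2^{O(n)}$ is polynomial in $k$, and
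\begin{equation}\label{eq:sizes}
k\le nw\le ew,\qquad d+1>\frac{mw}{6n}\ge\frac{w}{66}.
\end{equation}
Take $G_1,G_2,\lambda$ from Lemma~\ref{lem:inner}, let $R=R_{\{0,\ldots,d-1\}}$, and define
\[
a=G_1(X^w)R,\qquad b=G_2(X^w),\qquad M=abR .
\]
As $\deg R=de\le mw/2$, we have for large $k$
\begin{equation}\label{eq:degrees}
\deg b\le s:=\deg a\le\frac{3mw}{2},\qquad \deg M\le 3mw\le \frac k3 .
\end{equation}
Since $m<e$, the polynomials $b$ and $R$ are coprime by Lemma~\ref{lem:outer}(i). Let $\alpha_0$ be the polynomial of degree less than $\deg(bR)$ with
\begin{equation}\label{eq:alpha}
\alpha_0\equiv\lambda(X^w)\pmod b,\qquad \alpha_0\equiv0\pmod R .
\end{equation}
So far, everything is computed deterministically in time polynomial in $k$.

\begin{theorem}\label{thm:main}
Let $k$ be large enough. For every $g\in\F_2[X]$ of degree $k-\deg M$, put
\[
\alpha=\alpha_0+bRg,\qquad f=a\alpha+b .
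\]
Then $\deg f=k$, and the minimum distance of $\W(f,\alpha)$ exceeds $10^{-5}k$.
\end{theorem}
\begin{proof}
We have $\deg\alpha=k-s$, so $\deg f=k$ and Lemma~\ref{lem:burst} applies. Let $(x,y)$ be a nonzero codeword, and let $u,v$ be as in~\eqref{eq:uv}. By~\eqref{eq:uv} and~\eqref{eq:alpha},
\begin{align*}
x&\equiv u &&\pmod{G_1(X^w)},\\
y&\equiv\lambda(X^w)u &&\pmod{G_2(X^w)} .
\end{align*}
By~\eqref{eq:degrees}, the burst $u$ has degree less than $3mw/2$. Lemma~\ref{lem:dilution} now shows that every column triple $(x_r,y_r,u_r)$ satisfies~\eqref{eq:inner}.

We claim that more than $d$ of these triples are nonzero. If $v\neq0$, then $x+u=va$ is a nonzero multiple of $R$. If $v=0$, then $y=\alpha x$ is a nonzero multiple of $R$. In both cases the multiple has degree less than $k\le ew$, and the claim follows from Lemma~\ref{lem:outer}(ii).

Lemma~\ref{lem:inner} and~\eqref{eq:sizes} give
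\[
\wt(x)+\wt(y)>\frac{w}{66}\cdot\frac{n}{1024}\ge\frac{k}{67584}. \qedhere
\]
\end{proof}

The theorem leaves at least $2k/3$ coefficients of $g$ free. We use them to make the modulus irreducible.

\begin{corollary}\label{cor:irreducible}
There is a randomized algorithm that, for every large $k$, runs in expected time polynomial in $k$ and outputs an irreducible $f$ of degree $k$ and a multiplier $\alpha$. For every possible output, the Wozencraft code $\W(f,\alpha)$ has minimum distance greater than $10^{-5}k$.
\end{corollary}
\begin{proof}
We have $f=(a\alpha_0+b)+Mg$. As $g$ varies, $f$ runs through all $2^{k-\deg M}$ polynomials of degree $k$ in one residue class modulo $M$. This class is coprime to $M$. Indeed, $a$ and $b$ are coprime, and so are $\lambda(X^w)$ and $b$. We have $f\equiv b\pmod a$ and $f\equiv a\lambda(X^w)\pmod b$, and every irreducible factor of $M$ divides $ab$.

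By the prime polynomial theorem for arithmetic progressions (see~\cite{Wan}), a residue class coprime to $M$ contains
\[
\frac{2^k}{k\,\varphi(M)}+O\!\left(\frac{(1+\deg M)\,2^{k/2}}{k}\right)
\]
irreducible polynomials of degree $k$. Here $\varphi(M)\le2^{\deg M}$ is the number of units modulo $M$, and the implied constant is absolute. Since $\deg M\le k/3$, a uniformly chosen $g$ gives an irreducible $f$ with probability at least $1/(2k)$ for large $k$. Irreducibility over $\F_2$ can be tested deterministically in polynomial time. We sample $g$ until the test succeeds, and apply Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
The polynomial $g$ is a certificate. Given $g$, anyone can confirm in deterministic polynomial time that $\W(f,\alpha)$ is a Wozencraft code with the stated distance. No such certificate is known for a uniformly random multiplier.
\end{remark}

\subsection{Decoding}

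\begin{proposition}\label{prop:decoding}
For large $k$, the codes of Theorem~\ref{thm:main} can be decoded from any $10^{-5}k/4$ errors in deterministic polynomial time.
\end{proposition}
\begin{proof}
For each $r$, find by exhaustive search a triple satisfying~\eqref{eq:inner} whose first two entries are closest to the received columns. The solutions of~\eqref{eq:inner} form a linear space. By Lemma~\ref{lem:inner}, the result is therefore the true triple $(x_r,y_r,u_r)$ unless the two columns contain more than $n/2048$ errors. The number of wrong triples is at most $2048\cdot10^{-5}w/4<w/195$, which is at most $d/2$ for large $k$.

The polynomial $x+u=va$ is a multiple of $R$ of degree less than $k$. We recover it by Lemma~\ref{lem:outer}(iii) and obtain $v$. In the same way we then recover $y+vb=\alpha u$, which is also a multiple of $R$. This yields $u$, and hence $x=u+va$.
\end{proof}

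\section{Deterministic Constructions for More General Code Families}
\label{sec:general}

We now remove the search for a modulus. We first work in a fixed field, then deduce a result for quasi-cyclic codes, and finally treat convolutional codes.

\subsection{Wozencraft Codes with a Fixed Modulus}

Let $k=2\cdot3^j$ and $f_j=X^k+X^{k/2}+1$. This polynomial is irreducible over $\F_2$ for every $j\ge0$~\cite{vanLint}. Put $K=\F_2[X]/(f_j)$.

Let $n=2\cdot3^i$ be the smallest number of this form with $n\ge2\log k$, so that $n<6\log k$. In this subsection,
\[
w=k/n,\qquad q=2^n .
\]
For large $j$, the integer $w\ge3$ is a power of $3$, and $k^2\le q<k^6$. We have $f_j(X)=f_i(X^w)$. With $\F_q=\F_2[Y]/(f_i)$ and $\eta$ the class of $Y$, this gives
\[
K=\F_q[X]/(X^w-\eta).
\]
The columns of an element of $K$ are its $w$ coefficients over $\F_q$. Since $X^w-\eta$ is irreducible, $\eta$ is not a cube in $\F_q$.

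The polynomial $X^w-\eta$ has no roots in $\F_q$, so Lemma~\ref{lem:outer} is not available. The following lemma replaces it.

\begin{lemma}\label{lem:elliptic}
Fix $c\ge2$. Let $w\ge3$ be a power of $3$, let $q\ge(c+3)^2w^2$ be a power of $4$, and let $\eta\in\F_q$ be a non-cube. Put $K=\F_q[X]/(X^w-\eta)$. In deterministic time polynomial in $q$, one can compute a $K$-submodule $V\subseteq K^c$ of dimension $(c-1)w$ over $\F_q$ in which every nonzero element has at least $w$ nonzero coefficients over $\F_q$.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:elliptic}.
\end{proof}

We view an element of $K^c$ as a binary word of length $ck$ by writing its components one after another.

\begin{theorem}\label{thm:fixed}
Fix $c\ge3$ and $0<\eps<1$. There is a $\delta>0$ such that, for all large $j$, the following can be computed deterministically in time polynomial in $k=2\cdot3^j$:
\begin{itemize}
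\item[(i)] a multiplier $\alpha$ for which $\W(f_j,\alpha)$ has minimum distance at least $k/(6\log k)$;
\item[(ii)] a $K$-subspace of $K^c$ of dimension $c-2$ in which every nonzero word has at least $\delta k$ ones outside any interval of at most $(1-\eps)k$ positions.
\end{itemize}
For $c=3$, the code in (ii) has the form $\{(x,\alpha x,\alpha'x):x\in K\}$.
\end{theorem}
\begin{proof}
Lemma~\ref{lem:elliptic} applies for large $j$, because $q\ge n^2w^2$.

For (i), use the lemma with two components. Then $V$ is a line in $K^2$. It does not contain $(0,1)$, so it is spanned by some $(1,\alpha)$. Its binary distance is at least $w>k/(6\log k)$.

For (ii), choose $0<\delta_1<1$ with $c\,h_2(\delta_1/c)\le\eps/2$, and put $\ell=\lceil(1-\eps)n\rceil$. Call a nonzero vector in $\F_q^c=\F_2^{cn}$ \emph{light} if it has at most $\delta_1n$ ones outside some interval of $\ell$ positions. For large $n$, the number of light vectors is at most
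\[
cn\,2^{\ell}\,2^{\eps n/2}\le 2cn\,2^{-\eps n/2}\,q<q .
\]
A fixed nonzero vector is orthogonal to a uniformly chosen $(\lambda_1,\ldots,\lambda_c)\in\F_q^c$ with probability $1/q$. Hence some choice is orthogonal to no light vector, and we find one by exhaustive search.

The elements $(z_1,\ldots,z_c)\in V$ with $\sum_l\lambda_lz_l=0$ form a $K$-subspace of dimension at least $c-2$. Take a subspace of it of dimension exactly $c-2$, and let $z$ be a nonzero word in it. By Lemma~\ref{lem:elliptic}, the vector $(z_{1,r},\ldots,z_{c,r})$ is nonzero for at least $w/c$ indices $r$. Since the $\lambda_l$ lie in $\F_q$, each such vector is orthogonal to $(\lambda_1,\ldots,\lambda_c)$, and so it is not light. As $w$ divides $k$, this vector is the $r$th column of the whole binary word. By Lemma~\ref{lem:dilution}(i), an interval of at most $(1-\eps)k$ positions covers at most $\ell$ consecutive positions of it. Thus at least $(w/c)\delta_1n=\delta_1k/c$ ones lie outside the interval.

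Finally, let $c=3$. Vectors of weight one are light, so every $\lambda_l$ is nonzero. If the generator of the code had first component zero, the code would contain $(0,\lambda_3,\lambda_2)$. This word has only one nonzero column, which is impossible for $w>3$. The generator can therefore be scaled to $(1,\alpha,\alpha')$.
\end{proof}

\begin{remark}\label{rem:puncture}
Puncturing the end of a word is a burst erasure. With $c=3$, the theorem shows that $(x,\alpha x)$, followed by only the first $\lceil\eps k\rceil$ bits of $\alpha'x$, already has linear distance. The rate of this deterministic code tends to $1/(2+\eps)$.
\end{remark}

\subsection{Systematic Quasi-Cyclic Codes}

\begin{corollary}\label{cor:circulant}
There is a $\delta'>0$ with the following property. For every power $N$ of $3$, one can compute in deterministic polynomial time two binary $N\times N$ circulant matrices $\mathbf A$ and $\mathbf B$ such that $[\,\mathbf I\mid\mathbf A\mid\mathbf B\,]$ generates a code of minimum distance at least $\delta'N$.
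\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:fixed}(ii) with $c=3$ and $\eps=1/2$. It gives a constant $\delta$ and multipliers $\alpha_j,\alpha_j'$ for all $j\ge j_0$. The $f_j$ with $3^{j+1}\le N$ are distinct irreducible factors of $X^N-1$. By the Chinese remainder theorem, we can choose $A$ and $B$ with $A\equiv\alpha_j$ and $B\equiv\alpha_j'$ modulo $f_j$ for all such $j\ge j_0$. The code consists of the words $(x,Ax,Bx)$ modulo $X^N-1$.

Let $x\neq0$ have least cyclic period $N'$. If $N'\le3^{j_0}$, then $\wt(x)\ge N/3^{j_0}$. Otherwise $N'=3^{j+1}$ with $j\ge j_0$. Let $x'$ be one period of $x$. The weight of the codeword is $N/N'$ times the weight of $(x',Ax',Bx')$ modulo $X^{N'}-1$.

The multiples of $f_j=(X^{N'}-1)/(X^{N'/3}-1)$ have period $N'/3$, so $f_j$ does not divide $x'$. Reducing $(x',Ax',Bx')$ modulo $f_j$ therefore gives a word of weight at least $2\delta N'/3$. This reduction replaces each monomial of degree less than $N'$ by at most two monomials. Hence one period has weight at least $\delta N'/3$, and we can take $\delta'=\min\{3^{-j_0},\delta/3\}$.
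\end{proof}

\subsection{Time-Invariant Convolutional Codes}

A binary time-invariant convolutional code with $c$ outputs is the kernel of a matrix over $\F_2[X]$ with $c$ columns, where $X$ is the delay operator. Its free distance is the least weight of a nonzero polynomial vector in the kernel. Its overall constraint length is the number of memory cells of a minimal basic, and hence non-catastrophic, encoder. If the matrix has full row rank, this number is at most the largest degree of a full-size minor~\cite{Forney70}.

\begin{theorem}\label{thm:conv}
For every $c\ge3$ there is a $\delta>0$ with the following property. For every large $\nu$, one can construct in deterministic time polynomial in $\nu$ a binary time-invariant convolutional code with $c-2$ inputs, $c$ outputs, overall constraint length at most $\nu$, and free distance at least $\delta\nu$.
\end{theorem}
\begin{proof}
Let $t$ be the largest integer with $4t(2^t-1)\le\nu$, and define $w$ and $e$ by~\eqref{eq:we}. Then $4tw\le\nu<12tw$.

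We first choose the checks for one column. Fix $0<\delta_1<1$ with $c\,h_2(\delta_1/c)<1$. Let $\lambda_1,\ldots,\lambda_c\in\F_2[Y]$ be independent and uniform of degree less than $t$. Suppose that $y=(y_1,\ldots,y_c)$ has entries of degree less than $t$ and $y(0)\neq0$. Then some $y_l$ is a unit modulo $Y^t$, so $\sum_l\lambda_ly_l$ is uniform modulo $Y^t$. Fewer than $2^t$ such vectors have weight at most $\delta_1t$. Exhaustive search thus finds $\lambda_1,\ldots,\lambda_c$ for which none of them gives zero modulo $Y^t$. Consequently, every nonzero polynomial solution of $\sum_l\lambda_ly_l=0$ has weight greater than $\delta_1t$. To see this, divide the solution by the largest possible power of $Y$ and truncate it modulo $Y^t$.

Next, let $d=\lfloor w/c\rfloor$ and take disjoint intervals $J_1,\ldots,J_c$ with $d$ elements each. Put $Q_l=\prod_{l'\ne l}R_{J_{l'}}$. Our code is the kernel of
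\[
\begin{pmatrix}
\lambda_1(X^w)&\cdots&\lambda_c(X^w)\\
Q_1(X)&\cdots&Q_c(X)
\end{pmatrix}.
\]

Let $z$ be a nonzero polynomial codeword. Write $z=p(X^w)^iz'$, where some component $z_l'$ is not divisible by $p(X^w)$. The vector $z'$ also satisfies the second check. The polynomial $R_{J_l}$ divides $Q_{l'}$ for $l'\neq l$ and is coprime to $Q_l$, so it divides $z'_l$. By Lemma~\ref{lem:outer}(ii), $z'_l$ has more than $d$ nonzero columns. By Lemma~\ref{lem:dilution}(ii), so does $z_l$. The first check holds separately in every column, and hence
\[
\wt(z)>(d+1)\delta_1t>\frac{\delta_1tw}{c}>\frac{\delta_1}{12c}\,\nu .
\]

Both rows of the matrix are nonzero. If they were proportional, the code would contain a nonzero vector over $\F_2[X^w]$. Such a vector has a single nonzero column, which we have just excluded. The matrix therefore has rank two, and the code has $c-2$ inputs. Its $2\times2$ minors have degree at most $tw+(c-1)de\le4tw\le\nu$.
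\end{proof}

\section{Conclusions}
\label{sec:conclusions}

We have shown that the reduction in a Wozencraft code can be treated as a burst of erasures and diluted over short column codes. This gives efficiently decodable rate-$1/2$ Wozencraft codes with certified linear distance, constructed with zero error in expected polynomial time. The same decomposition into columns gives deterministic constructions of
\begin{itemize}
\item rate-$1/2$ Wozencraft codes of distance $\Omega(k/\log k)$ for a fixed trinomial modulus,
\item rate-$1/3$ Wozencraft codes that keep linear distance after any burst of $(1-\eps)k$ erasures,
\item asymptotically good systematic quasi-cyclic codes of index three, and
\item time-invariant convolutional codes of rate $(c-2)/c$ with linear free distance.
\end{itemize}

Several questions remain open. One is to find an irreducible member of the residue class in Corollary~\ref{cor:irreducible} deterministically. Others are to reach linear distance for double circulant codes and for convolutional codes with two outputs, and to bring the constants closer to the Gilbert--Varshamov bound.

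\appendices

\section{Proof of Lemma~\ref{lem:elliptic}}
\label{app:elliptic}

We construct an algebraic-geometry code on an elliptic curve, on which translation by a torsion point acts as multiplication by $X$. The standard facts about divisors and isogenies used below can be found in~\cite[Ch.~II, III and V]{Silverman}.

\subsection*{The Curve}

For every odd integer $a$ with $|a|\le2\sqrt q$, there is an elliptic curve over $\F_q$ whose group of rational points is cyclic of order $q+1-a$~\cite{Waterhouse,Ruck}. Since $2w\le4\sqrt q$, we can choose this order to be a multiple of $2w$. Hence there is a curve $E$ with a rational point $T$ of order $w$, and we find $E$ and $T$ by exhaustive search. The group $E(\F_q)$ has at least $(\sqrt q-1)^2\ge(c+2)w$ elements.

Let $\tau$ be translation by $T$, and let $0_E$ be the neutral element. For $W\in E(\F_q)$, put $\Delta=(W)-(0_E)$. The divisor $\tau^*\Delta-\Delta$ has degree zero and its points sum to $0_E$. It therefore equals $\dv h$ for some $h\in\F_q(E)$. For $r\ge0$, let
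\[
h^{[r]}=\prod_{i=0}^{r-1}h\circ\tau^i,\qquad\text{so that}\qquad \dv h^{[r]}=(\tau^r)^*\Delta-\Delta .
\]
In particular, $\gamma=h^{[w]}$ is a nonzero constant in $\F_q$.

\subsection*{The Choice of $W$}

We claim that $\gamma$ is a non-cube for some $W$. This is a form of the non-degeneracy of the Tate pairing~\cite{FR}, and we include a direct proof.

Let $T_3=(w/3)T$ and $\sigma=\tau^{w/3}$. Let $\phi:E\to E'=E/\langle T_3\rangle$ be the quotient isogeny, and let $\hat\phi$ be its dual. The Frobenius map fixes $T_3$ and has determinant $q\equiv1\pmod3$ on $E[3]$. It therefore acts trivially on $E[3]/\langle T_3\rangle\cong\ker\hat\phi$. Thus $\hat\phi$ is not injective on $E'(\F_q)$. Isogenous curves have equally many rational points, so there is a point
\[
W\in E(\F_q)\setminus\hat\phi\bigl(E'(\F_q)\bigr).
\]

Suppose that $\gamma=\rho^3$ for this $W$, with $\rho\in\F_q^*$. The norm of $h^{[w/3]}$ under the group $\langle\sigma\rangle$ of order three is $\gamma$. Hence $h^{[w/3]}/\rho$ has norm one. By Hilbert's Theorem~90, it equals $g/(g\circ\sigma)$ for some nonzero $g\in\F_q(E)$. Taking divisors shows that $\Delta+\dv g$ is invariant under $\sigma$.

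As $\phi$ is unramified with Galois group $\langle\sigma\rangle$, we get $\Delta+\dv g=\phi^*\Delta'$ for an $\F_q$-rational divisor $\Delta'$ of degree zero on $E'$. The class of $\Delta'$ corresponds to a point $W'\in E'(\F_q)$, and $\phi^*$ acts on such classes as $\hat\phi$. Hence $W=\hat\phi(W')$, a contradiction. This proves the claim, and we find a suitable $W$ by trying all rational points.

\subsection*{The Code}

The group $\F_q^*/(\F_q^*)^w$ is a cyclic $3$-group, and every non-cube generates it. We can therefore write $\eta=\kappa^w\gamma^s$, with $\kappa\in\F_q^*$ and a positive integer $s<w$ that is not divisible by $3$. Put
\[
D=\Delta+(c-1)\sum_{r=0}^{w-1}(rT).
\]
The space $L(D)$, consisting of zero and the functions $g\in\F_q(E)$ with $\dv g+D\ge0$, has dimension $\deg D=(c-1)w$ by the Riemann--Roch theorem. Since $(\tau^s)^*D-D=\dv h^{[s]}$, the formula
\[
Sg=\kappa\,h^{[s]}\cdot(g\circ\tau^s)
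\]
defines an $\F_q$-linear map of $L(D)$ into itself. It satisfies
\[
S^wg=\kappa^wh^{[sw]}g=\kappa^w\gamma^sg=\eta g .
\]
In particular, $S$ is invertible.

Choose rational points $Z_1,\ldots,Z_c$ in distinct cosets of $\langle T\rangle$, avoiding the cosets of $0_E$ and $W$. Define an $\F_q$-linear map $\psi:L(D)\to K^c$ by
\[
\psi(g)_l=\sum_{r=0}^{w-1}(S^{-r}g)(Z_l)\,X^r,\qquad l=1,\ldots,c .
\]
Using $X^w=\eta$ and $\eta S^{-(w-1)}=S$, we obtain $\psi(Sg)=X\psi(g)$. The image $V$ of $\psi$ is therefore a $K$-submodule.

The support of $D$, and all zeros and poles of the functions $h^{[r]}$, lie in the two avoided cosets. Hence $(S^{-r}g)(Z_l)$ vanishes if and only if $g(Z_l-rsT)=0$. The $cw$ points $Z_l-rsT$ are distinct, because $sT$ has order $w$. A nonzero $g\in L(D)$ has at most $\deg D=(c-1)w$ zeros outside the support of $D$. Thus $\psi(g)$ has at least $w$ nonzero coefficients. In particular, $\psi$ is injective, and $V$ has the stated dimension.

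All searches above range over $q^{O(1)}$ candidates. The function $h$ and a basis of $L(D)$ are obtained in time polynomial in $q$ by standard algorithms for Riemann--Roch spaces~\cite{Hess}. \hfill\qed

\end{document}
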